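\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathscr C}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ww}{\mathfrak w}
\newcommand{\cb}{\overline\chi}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}

\title{The exact order of the large sieve\\
for characters of fixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

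\begin{document}
\maketitle

\begin{abstract}
Let $n\ge3$, and let $K$ be a number field containing the $n$th roots of
unity. We show that the matrix of $n$th-order residue characters, indexed
by squarefree ideals of norms up to $A$ and $B$, has squared norm of exact
order $A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}$ for all $A,B\ge1$.
This proves a conjecture of de Faveri, Dunn and Hoffstein in a stronger
form. It extends the sextic lower bound of Xu and Sang to every order and
every base field. It also removes the factors $(AB)^{\mp\eps}$ from that
bound and from the upper bounds of Heath-Brown and de Faveri.
At balance the squared norm is $cQ^{1+1/n}(1+O(Q^{-\delta}))$, with
$c,\delta>0$. The proof combines an inverse theorem for the large sieve
with a scaling law for chains of Gauss sums.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Residue characters of order at least three are not expected to satisfy an
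orthogonal large sieve, because they correlate with Gauss sums.
The size of this defect has been determined for three families, each time
up to an arbitrarily small power of the cutoffs. Here we determine it up
to a constant factor for every order, and asymptotically when the two
cutoffs are close.

Fix $n\ge3$ and a number field $K$ containing the $n$th roots of unity.
Let $S$ be a finite set of prime ideals, containing the divisors of $n$,
for which the ring of $S$-integers is principal. Let $I$ be the set of
integral ideals prime to $S$, and write $|a|$ for the norm of an ideal.
Let $(\chi_b)_{b\in I}$ be a family of $n$th-order Hecke characters in the
sense of Friedberg, Hoffstein and Lieman \cite{FHL}; the construction is
recalled in Section \ref{sec:setup}. Our object is
\[
 \Xi_n(A,B)=\sup_{\|\lambda\|=1}\ \sums_{|a|\le A}
          \Bigl|\sums_{|b|\le B}\lambda_b\chi_b(a)\Bigr|^2 .
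\]
The star restricts a sum to squarefree ideals of $I$, and $\|\cdot\|$ is
the $\ell^2$ norm. Using $\chi_a(b)$ instead only interchanges $A$ and $B$.
Implied constants may depend on $n$, $K$, $S$ and the family. Put
\[
 \Delta(A,B)=A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}.
\]

\subsection{The main results}

De Faveri, Dunn and Hoffstein \cite[(1.8)]{DDH} conjectured that
\begin{equation}\label{eq:conjecture}
 \Xi_n(A,B)=(AB)^{o(1)}\Delta(A,B)\qquad(\min(A,B)\to\infty).
\end{equation}
De Faveri \cite{DF} proved the upper bound
$\Xi_n\ll_\eps(AB)^\eps\Delta$. The lower bound
$\Xi_n\gg_\eps(AB)^{-\eps}\Delta$ was proved in \cite{DDH} for the cubic
family over $\mathbb Q(\sqrt{-3})$ and the quartic family over
$\mathbb Q(i)$, and by Xu and Sang \cite[Theorem 1.1]{XS} for the sextic
family over $\mathbb Q(\sqrt{-3})$. We prove \eqref{eq:conjecture} in
general, with no loss on either side.

\begin{theorem}\label{thm:order}
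For every $n\ge3$, every family as above, and all $A,B\ge1$,
\[
 \Xi_n(A,B)\asymp A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}.
\]
\end{theorem}

The classical cubic, quartic and sextic symbols are instances of these
families; see \cite[Section 2]{DF} and \cite[Section 2]{XS}. Thus the
sextic norm studied in \cite{XS} has exact order
$A+B+A^{5/6}B^{1/3}+A^{1/3}B^{5/6}$. Likewise, Heath-Brown's cubic large
sieve \cite[Theorem 2]{HB} holds with the constant $O(A+B+(AB)^{2/3})$,
and this order is attained.

Near balance we have an asymptotic formula.

\begin{theorem}\label{thm:asymptotic}
There are $\delta>0$ and a function $\Phi:(0,\infty)\to(0,\infty)$,
depending on the family, such that
\[
 \Xi_n(rQ,Q)=\Phi(r)\,Q^{1+1/n}\bigl(1+O(Q^{-\delta})\bigr)
\]
uniformly for $Q\ge2$ and $Q^{-\delta}\le r\le Q^\delta$.
\end{theorem}

For $n=6$ this replaces the bound $\Xi_6(Q,Q)\gg_\eps Q^{7/6-\eps}$ of
\cite{XS} by $\Xi_6(Q,Q)\sim\Phi(1)Q^{7/6}$. We obtain $\Phi$ as a limit
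and do not evaluate it. We make no claim about $n=2$, or about the prime
moments also treated in \cite{XS}.

\subsection{Two ranges and their common framework}

By symmetry, suppose that $A\ge B$. Poisson summation replaces the rows by
dual rows of norm up to $X=B^2/A$ and twists the coefficients by Gauss
sums. The dual rows that are $n$th powers contribute
$AX^{1/n}=A^{1-1/n}B^{2/n}$. The generic dual rows contribute less, by a
factor $(B/A)^{1/n}$. If $A\ge B^{1+\delta}$, this saving absorbs the loss
in de Faveri's bound, and the few remaining terms can be estimated without
loss.

At balance there is no such saving. We then lengthen the rows by a small
power and apply Poisson summation and duality several times. This gives an
inverse theorem: a vector that the matrix amplifies substantially
correlates with a sequence built by alternately multiplying by Gauss sums
and applying the matrix. Inner products of these sequences are multiple
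sums, which we call chains. We show that normalized chains are invariant,
up to a power saving, under a common dilation of all their variables.
An extremal vector can therefore be moved from one scale to another, and
$Q^{-1-1/n}\Xi_n(rQ,Q)$ converges. The size of the limit is read off from
the unbalanced range.

\subsection{Analytic inputs and earlier arguments}

Apart from the classical theory of Hecke $L$-functions, our only analytic
input is de Faveri's upper bound, stated as Theorem \ref{thm:DF}. We use
neither metaplectic forms, on which \cite{DDH} rests, nor the character
moment theorem imported in \cite{XS}.

Several ideas come from earlier work. The combination of lengthening,
Poisson summation and duality is due to Heath-Brown \cite{HBq,HB}, and was
extended to all orders by Blomer, Goldmakher and Louvel \cite{BGL}.
The treatment of coupled root numbers in Lemma \ref{lem:reflection} is de
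Faveri's \cite{DF}. Dunn and Radziwi\l\l\ \cite{DR} identified Gauss sums
as extremal coefficients for the cubic sieve, under GRH. Our unbalanced
lower bound follows the plan of Xu and Sang \cite{XS}: exclude small
primes, evaluate the Gauss vector on all rows by Poisson summation, and
then pass to squarefree rows. They also transport a single Gauss vector
between column scales, which is a precursor of our dilation argument.
The chains are modeled on Weyl group multiple Dirichlet series
\cite{BBCFH}. Deducing a decomposition from an inverse theorem by
convexity is standard in additive combinatorics \cite{Gowers}.

\paragraph{Organization.}
Section \ref{sec:setup} fixes notation and states the inputs. Section
\ref{sec:reflection} proves an inequality needed in both ranges, and
Section \ref{sec:unbalanced} settles the unbalanced range. Sections
\ref{sec:chains} and \ref{sec:inverse} contain the scaling law and the
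inverse theorem. Both main theorems are deduced in Section
\ref{sec:dilation}.

\section{Framework and analytic inputs}
\label{sec:setup}

\subsection{Characters and ray classes}

All sums over ideals run over $I$. We call an ideal $n$-free if it is not
divisible by the $n$th power of a prime, and mark sums over such ideals by
$\flat$. Every ideal is uniquely $ut^n$ with $u$ an $n$-free ideal, and
the notation $ut^n$ always has this meaning. The powerful part of $a$ is
$\prod_{v_p(a)\ge2}p^{v_p(a)}$. There are $O(H^{1/2})$ powerful ideals of
norm at most $H$. We write $\tau$ for the divisor function and
$\widetilde W(s)=\int_0^\infty W(x)x^{s-1}dx$. The number $\eps>0$ is
arbitrarily small and may change from line to line. Fix a smooth
$w:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Let $\mathfrak c$ be a modulus with support $S$ such that every
$x\equiv1\pmod{\mathfrak c}$ is a local $n$th power at each prime of $S$.
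For squarefree $q\in I$, let $\RR_q$ be the ray class group modulo
$\mathfrak cq$, divided by its $n$th powers. A \emph{character of level
$q$} is a character of $\RR_q$, extended by zero to ideals not prime to
$q$. The \emph{class} $[a]$ of $a$ is its image in $\RR_1$.

One fixes representatives $E$ of $\RR_1$ and compatible generators $m_E$
of these ideals over the $S$-integers. If $(a,b)=1$, write
$b=(x)E\mathfrak g^n$ with $x\equiv1\pmod{\mathfrak c}$ and $\mathfrak g$
prime to $a$. Then $\chi_b(a)=(xm_E/a)_n$. We need the following
properties; see \cite{FHL} and \cite[Section 2]{DF}.
\begin{enumerate}
\item[(F1)] $\chi_b(a)$ is completely multiplicative in each variable. It
is an $n$th root of unity if $(a,b)=1$, and is zero otherwise.
\item[(F2)] $\chi_a(b)=\mathfrak r([a],[b])\chi_b(a)$ for a bicharacter
$\mathfrak r$ of $\RR_1$.
\item[(F3)] $\chi_b$ has level $\rad b$. It is ramified at $p\notin S$
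exactly when $n\nmid v_p(b)$. Its local components at $S$ depend only on
$[b]$.
\end{enumerate}
The last assertion holds because $\chi_b$ is the Kummer character of
$xm_E$. By (F2), the transposed family $a\mapsto\chi_a(b)$ has the same
three properties.

For $\xi$ of level $q$, put $L(s,\xi)=\sum_a\xi(a)|a|^{-s}$. Mellin
inversion and the convexity bound \cite[Chapter 5]{IK} give, for $Y\ge1$,
\begin{align}
 \sum_a\xi(a)W(|a|/Y)&\ll(Y|q|)^\eps|q|^{1/2}
       \qquad(\xi\text{ nonprincipal}),\label{eq:PV}\\
 \sums_a\xi(a)W(|a|/Y)&=c_\xi\widetilde W(1)Y
       +O(Y^{3/4}|q|^{1/8+\eps}),\label{eq:sf-count}\\
 \sum_{(t,q)=1}W(|t|^n/Y)&=c_0\widetilde W(1/n)Y^{1/n}
       \prod_{p\mid q}(1-|p|^{-1})
       +O\Bigl(Y^{1/(2n)}\prod_{p\mid q}(1+|p|^{-1/2})\Bigr).
       \label{eq:power-count}
\end{align}
Here $c_0>0$. The constant $c_\xi$ vanishes unless $\xi$ is principal, in
which case $c_\xi\asymp\prod_{p\mid q}(1+|p|^{-1})^{-1}$. The errors depend
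on $W$ only through $\int|\widetilde W(s)|(1+|s|)^{O(1)}|ds|$, taken on the
lines $\Rea s=\eps$, $3/4$ and $1/(2n)$ respectively.

\subsection{The known sieve bound}

Write
\[
 P_\lambda(a)=\sum_b\lambda_b\chi_b(a),\qquad
 \MM=\MM(A,B)=A^{1-1/n}B^{2/n}.
\]

\begin{theorem}[{\cite[Theorem 1.1]{DF}}]\label{thm:DF}
If $A,B\ge1$ and $\lambda$ is supported on $n$-free ideals of norm at most
$B$, then
\[
 \sumf_{|u|\le A}|P_\lambda(u)|^2\ll_\eps(AB)^\eps\Delta(A,B)\|\lambda\|^2.
\]
\end{theorem}

By duality this also holds for the transposed family. We use nothing about
the family beyond (F1)--(F3) and Theorem \ref{thm:DF}, so it will suffice
to treat $A\ge B$.

We have $\chi_b(ut^n)=\chi_b(u)1_{(b,t)=1}$. Summing Theorem \ref{thm:DF}
over $t$, with row cutoff $A/|t|^n$, gives
\begin{equation}\label{eq:all-rows}
 \sum_{|a|\le A}|P_\lambda(a)|^2
       \ll(AB)^\eps\bigl(A+\MM+A^{1/n}B\bigr)\|\lambda\|^2 ,
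\end{equation}
since $A^{2/n}B^{1-1/n}\le\max(\MM,A^{1/n}B)$. If $A\ge B$, then
$A^{1/n}B\le\MM$.

\subsection{Root numbers and Poisson summation}

Let $\ww(\psi)$ be the root number of the primitive character inducing
$\psi$. The numbers $\gamma(m)$ in the next lemma are normalized Gauss
sums.

\begin{lemma}\label{lem:root}
There are numbers $\gamma(m)$ of modulus one, indexed by squarefree $m$,
such that
\begin{equation}\label{eq:twisted}
 \gamma(mm')=\gamma(m)\gamma(m')\chi_m(m')\chi_{m'}(m)
                         \qquad\text{if }(m,m')=1,
\end{equation}
and with the following property. Let $\xi$ be a primitive character of
finite order, and let $f$ be the part of its conductor prime to $S$.
If $m_1m_2$ is squarefree and prime to $f$, then
\[
 \ww(\xi\chi_{m_1}\cb_{m_2})
   =\kappa\,\gamma(m_1)\overline{\gamma(m_2)}\,
          \xi(m_1m_2)\chi_{m_1}(f)\cb_{m_2}(f),
\]
where $|\kappa|=1$ and $\kappa$ depends only on $\xi$, $[m_1]$ and $[m_2]$.
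\end{lemma}

\begin{proof}
Factor $\ww$ into local root numbers \cite[Section 3]{Tate}. Let $\ww^S$
be their product over the primes $p\notin S$, and put
$\gamma(m)=\ww^S(\chi_m)$. If $\psi_2$ is unramified at $p$ and $\psi_1$
has conductor exponent $j$, then
$\ww_p(\psi_1\psi_2)=\ww_p(\psi_1)\ww_p(\psi_2)\psi_2(p)^j$. Hence
\[
 \ww^S(\psi_1\psi_2)=\ww^S(\psi_1)\ww^S(\psi_2)\psi_1(f_2)\psi_2(f_1)
\]
when the conductors $f_1,f_2$ away from $S$ are coprime. This gives
\eqref{eq:twisted}. Next,
$\ww_p(\overline\psi)=\psi_p(-1)\overline{\ww_p(\psi)}$, and all infinite
places are complex. By the product formula and (F3), the quotient
$\ww^S(\cb_m)/\overline{\gamma(m)}$ therefore depends only on $[m]$.
Now apply the displayed identity twice. The factors at $S$ and the product
$\chi_{m_1}(m_2)\cb_{m_2}(m_1)$ go into $\kappa$, by (F3) and (F2).
\end{proof}

\begin{lemma}\label{lem:poisson}
\textup{(a)} Let $\xi$ have level $q$, let $b_1b_2$ be squarefree and prime
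to $q$, and put $\psi=\xi\chi_{b_1}\cb_{b_2}$. Then
\[
 L(s,\psi)=\gamma(b_1)\overline{\gamma(b_2)}\,|b_1b_2|^{1/2-s}
                         G(s)L(1-s,\overline\psi),
\]
where $G$ depends only on $q$, $\xi$ and the images of $b_1,b_2$ in
$\RR_q$. It is holomorphic for $\Rea s<1$, and
$G(s)\ll(|q|(1+|s|))^{O(1)}$ for $-1\le\Rea s\le1-1/(2n)$.

\textup{(b)} Let $b_1,b_2$ be $n$-free, with $[b_1]=[b_2]$. Let $\psi$ be
the primitive character inducing $\chi_{b_1}\cb_{b_2}$, and $\ff\in I$ its
conductor. Then
\[
 \sum_aw\Bigl(\frac{|a|}A\Bigr)\chi_{b_1}(a)\cb_{b_2}(a)
 =O(A)1_{b_1=b_2}+\frac{\ww(\psi)A}{|\ff|^{1/2}}
   \sum_{e\mid\rad(b_1b_2)/\ff}\frac{\mu(e)\psi(e)}{|e|}
   \sum_k\overline\psi(k)\,w^\#\Bigl(\frac{A|k|}{|e\ff|}\Bigr).
\]
Here $w^\#$ is a fixed function. Its Mellin transform is holomorphic for
$\Rea s>0$, decays rapidly in vertical strips, and is nonzero at $s=1/n$.
\end{lemma}

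\begin{proof}
Let $\psi$ be primitive of finite order and conductor $\mathfrak F$, and
let $L^T$ be its $L$-function with the Euler factors at a finite set $T$
removed. The functional equation reads
$L^T(s,\psi)=\ww(\psi)|\mathfrak F|^{1/2-s}G_T(s)L^T(1-s,\overline\psi)$,
where
\[
 G_T(s)=|d_K|^{1/2-s}
   \Bigl((2\pi)^{2s-1}\frac{\Gamma(1-s)}{\Gamma(s)}\Bigr)^{[K:\mathbb Q]/2}
   \prod_{p\in T}\frac{1-\psi(p)|p|^{-s}}{1-\overline\psi(p)|p|^{s-1}} .
\]
For (a), let $T$ consist of $S$ and the divisors of $q$, and apply Lemma
\ref{lem:root}. By (F2) and (F3), the local components at $T$ depend only
on the stated data.

In (b), $\psi$ is locally trivial at $S$. Thus $G_S$ is independent of
$\psi$, and both $G_S(s)$ and $L^S(s,\psi)$ vanish at $s=0$, the only pole
of $\widetilde w$. Detect the condition $(a,\rad(b_1b_2)/\ff)=1$ by
M\"obius inversion, apply Mellin inversion, and move to $\Rea s=-1$.
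There is a pole at $s=1$ only if $b_1=b_2$, and its total contribution is
$O(A)$. The functional equation gives the formula, where $w^\#$ has Mellin
transform $\widetilde w(1-s)G_S(1-s)$. This is positive at $s=1/n$.
\end{proof}

\section{A reflection inequality}
\label{sec:reflection}

We need a form of de Faveri's Poisson step that retains the dual
coefficients. For a sequence $\lambda$ on $n$-free ideals and an $n$-free
ideal $y$, put $\lambda^y_m=\lambda_{ym}$ if $m$ is squarefree and prime to
$y$, and $\lambda^y_m=0$ otherwise. If $\lambda$ is supported on
$|b|\le B$, the divisor bound gives
\begin{equation}\label{eq:divisor}
 \sum_y\|\lambda^y\|^2\ll B^\eps\|\lambda\|^2 .
\end{equation}

\begin{lemma}\label{lem:reflection}
Let $A,B\ge1$, $Z=2AB$ and $X=B^2/A$. Let $\lambda$ be supported on
$n$-free ideals of one class with $B/4\le|b|\le B$. Then
\begin{equation}\label{eq:reflection}
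 \sum_{|a|\le A}|P_\lambda(a)|^2\ll A\|\lambda\|^2+Z^\eps\MM\sum_yT_y,
\end{equation}
where
\[
 T_y=\sup\frac{z^{1-1/n}}{BU^{1/n}}\sumf_{|u|\le U}
   \Bigl|\sum_m\lambda^y_m\gamma(m)\xi(m)(|ym|/B)^s\,\cb_m(u)\Bigr|^2 .
\]
The supremum is over $1\le z\le|y|$, $1\le U\le Z^\eps X/z$, characters
$\xi$ of level $\rad y$, and $s$ with $|\Rea s|\le1$, $|\Ima s|\le Z^\eps$.
An empty supremum is zero. Moreover,
\begin{equation}\label{eq:Ty}
 \MM T_y\ll Z^\eps\bigl\{B+|y|^{-1/n}(\MM+A^{1/n}B)\bigr\}\|\lambda^y\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Insert $w(|a|/A)$, open the square, and apply Lemma
\ref{lem:poisson}(b). The polar terms give $O(A\|\lambda\|^2)$.
Write $b_i=d_ih_im_i$, where $d_i$ is the part of $b_i$ at primes dividing
both $b_1$ and $b_2$, and $h_i$ is the powerful part of $b_i/d_i$. Put
\[
 \rho_i=\rad h_i,\qquad \nu_i=h_i/\rho_i,\qquad z_i=|d_i\nu_i| .
\]
Since $\rad\nu_i=\rho_i$, the ideal $\nu_i$ determines $h_i$. Let $f$ be
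the product of the primes at which $d_1$ and $d_2$ have different
exponents. Then
\[
 \ff=f\rho_1\rho_2m_1m_2,\qquad |\ff|=\frac{|fb_1b_2|}{z_1z_2},\qquad
 ef\mid\rad d_1=\rad d_2 .
\]
By the decay of $w^\#$ we may restrict to $|k|\le Z^\eps|ef|X/(z_1z_2)$,
with negligible error. In this range
\begin{equation}\label{eq:merged}
 |k\nu_2|\le Z^\eps X/z_1,\qquad |k\nu_1|\le Z^\eps X/z_2 .
\end{equation}

Fix $d_i,h_i,e,k$. This fixes the classes of $m_1$ and $m_2$. By Lemma
\ref{lem:root} and (F2),
\[
 \ww(\psi)\psi(e)\overline\psi(k)
  =c\,\gamma(m_1)\xi_1(m_1)\cb_{m_1}(k\nu_2)\,
          \overline{\gamma(m_2)\xi_2(m_2)}\,\chi_{m_2}(k\nu_1),
\]
where $|c|\le1$ and $c$ is independent of $m_1,m_2$. Here
$\xi_1(m)=\chi_{d_1h_1}(m)\cb_{d_2}(m)\chi_m(ef\rho_1)$, and $\xi_2$ is
defined symmetrically. The right side vanishes unless
$(m_1,h_2)=(m_2,h_1)=1$, so these two conditions may be omitted.

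Separate the variables in $w^\#$ by Mellin inversion on the line of real
part $\eps$, truncated at height $Z^\eps$. Remove the condition
$(m_1,m_2)=1$ by a M\"obius sum over $g\mid m_1,m_2$, and use
\eqref{eq:twisted}. Each resulting term is
\[
 \ll Z^\eps\frac AB(z_1z_2)^{1/2}|F_1(k\nu_2)F_2(k\nu_1)|
 \le Z^\eps\frac AB\bigl(z_1|F_1(k\nu_2)|^2+z_2|F_2(k\nu_1)|^2\bigr).
\]
Here $F_i(l)$ is an inner sum of the kind appearing in $T_y$, with
$y=d_ih_ig$ and with $l$ in place of $u$. Note that $z_i\le|y|$.

By symmetry we consider only $F_1$. This function does not depend on $k$
or $h_2$, so we merge $l=k\nu_2$ into one variable. Given $y$ and $l$,
there are $O(Z^\eps)$ choices for all the other ideals. Write $l=ut^n$.
By \eqref{eq:merged}, a dyadic range $U/2<|u|\le U$ allows
$O(Z^\eps(X/(z_1U))^{1/n})$ values of $t$. The sum $F_1(ut^n)$ depends on
$t$ only through the condition $(m,t)=1$. Remove this by a M\"obius sum
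over $g'\mid(m,t)$ and Cauchy's inequality, at a cost $\tau(t)$. Then drop
the condition $g'\mid t$ and replace $y$ by $yg'$. Since
\[
 \frac AB\,z\Bigl(\frac X{zU}\Bigr)^{1/n}=\MM\,\frac{z^{1-1/n}}{BU^{1/n}},
\]
we obtain \eqref{eq:reflection}.

For \eqref{eq:Ty}, apply Theorem \ref{thm:DF} with column cutoff
$M=B/|y|$. For $1\le U\le L$ we have
$U^{-1/n}\Delta(U,M)\ll L^{1-1/n}+M+L^{1-2/n}M^{2/n}$. Take $L=Z^\eps X/z$
and use $z\le|y|$. This gives
\[
 BT_y\ll Z^\eps\bigl\{X^{1-1/n}+|y|^{-1/n}(B+X^{1-2/n}B^{2/n})\bigr\}
                                             \|\lambda^y\|^2,
\]
which is \eqref{eq:Ty} because $\MM=AX^{1/n}$.
\end{proof}

The decay in $|y|$ shows that rows with a large powerful part carry little
energy, unless they are close to $n$th powers.

\begin{corollary}\label{cor:tails}
Let $\lambda$ be supported on $n$-free ideals of norm at most $B$.

\textup{(a)} The $n$-free $u$ with $|u|\le A$ whose powerful part has norm
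greater than $H$ satisfy
\[
 \sum_u|P_\lambda(u)|^2\ll(AB)^\eps
 \bigl\{A+B+H^{-1/n}(A^{2/n}B^{1-1/n}+AB^{1/n})\bigr\}\|\lambda\|^2 .
\]

\textup{(b)} For $D\ge1$, let $\mathcal E_D$ be the set of $a=ut^n$ for
which both $u$ and the powerful part of $a$ have norm greater than $D$.
Then
\[
 \sum_{a\in\mathcal E_D,\ |a|\le B}|P_\lambda(a)|^2
         \ll B^{1+1/n+\eps}D^{-1/(2n(n+1))}\|\lambda\|^2 .
\]
\end{corollary}

\begin{proof}
For (a), split $u$ into classes and dyadic ranges, and use duality and
(F2) to make $u$ the column variable. In Lemma \ref{lem:reflection} only
$|y|>H$ can then occur. Apply \eqref{eq:Ty} and \eqref{eq:divisor}.

For (b) we may assume $D\le B$. Put $T=D^{1/(2n+2)}$. By Theorem
\ref{thm:DF}, the rows with $T<|t|\le(B/D)^{1/n}$ contribute
\[
 \ll B^\eps\sum_t(B+B^{1+1/n}|t|^{-2})\|\lambda\|^2
       \ll B^{1+1/n+\eps}(D^{-1/n}+T^{-1})\|\lambda\|^2 .
\]
If $|t|\le T$, the powerful part of $u$ has norm greater than
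$D/T^{n+1}=D^{1/2}$. By (a), these rows contribute
$\ll TD^{-1/(2n)}B^{1+1/n+\eps}\|\lambda\|^2$.
\end{proof}

\section{Unbalanced cutoffs}
\label{sec:unbalanced}

Let $\Upsilon(A,B)$ be defined like $\Xi_n(A,B)$, with squarefree columns
but unrestricted rows.

\begin{proposition}\label{prop:unbalanced}
Fix $0<\delta<1$. For $B\ge1$ and $B^{1+\delta}\le A\le B^2$,
\[
 \Xi_n(A,B)\asymp_\delta\Upsilon(A,B)\asymp_\delta A^{1-1/n}B^{2/n}.
\]
\end{proposition}

In this section constants may depend on $\delta$, and we may take $B$
large. Put $r=A/B$ and $X=B^2/A$. Then $B^\delta\le r\le B$,
$1\le X\le B$ and $\MM=AX^{1/n}$.

\subsection{The upper bound}

We may assume that $\lambda$ is supported on one class. In Lemma
\ref{lem:poisson}(b), put $d=(b_1,b_2)$ and detect the coprimality of
$b_1/d$ and $b_2/d$ by a M\"obius sum over $g$. With Lemma \ref{lem:root}
this gives
\begin{equation}\label{eq:gram}
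\begin{split}
 &\sum_aw(|a|/A)|P_\lambda(a)|^2=O(A\|\lambda\|^2)\\
 &\quad+\sum_{d,g}\sum_{e\mid d}\frac{\kappa_d\mu(e)\mu(g)A}{|eg|}
  \sum_{(k,g)=1}\sum_{m_1,m_2}
  \frac{\beta_{m_1}\overline{\beta_{m_2}}\,\cb_{m_1}(k)\chi_{m_2}(k)}
       {|m_1m_2|^{1/2}}\,
  w^\#\Bigl(\frac{A|k|}{|eg^2m_1m_2|}\Bigr),
\end{split}
\end{equation}
where $|\kappa_d|=1$ and $\beta_m=\lambda_{dgm}\gamma(gm)\chi_m(e)$.
The argument of $w^\#$ is at least $|k|/X$, so the terms with $|k|>B^2$
are negligible.

Write $k=ut^n$. A \emph{piece} of \eqref{eq:gram} is obtained by fixing
$d,e,g$ and dyadic ranges $B_i/2<|dgm_i|\le B_i$ and $U/2<|u|\le U$, where
$B/B_i$ and $U$ lie in $\{1,2,4,\dots\}$. On a piece the argument of
$w^\#$ has size $U|t|^n/Y$, where
\[
 Y=\frac{|e|B_1B_2}{|d|^2A}\le\frac{B_i}{r|d|}\qquad(i=1,2).
\]
Separate $m_1$ from $m_2$ by Mellin inversion, on the line
$\Rea s=1/(2n)$ if $U|t|^n\le Y$ and on $\Rea s=2$ otherwise. We have
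\[
 \sum_t\min\bigl\{(U|t|^n/Y)^{-1/(2n)},(U|t|^n/Y)^{-2}\bigr\}
                  \ll(Y/U)^{1/n}\min(1,Y/U).
\]
By Cauchy's inequality in $u$, the piece is therefore
\begin{equation}\label{eq:piece}
 \ll\MM\,(B_1B_2/B^2)^{1/n}|d|^{-2/n}(E_1E_2)^{1/2},
\end{equation}
where
\[
 E_i=\frac{|d|\min(1,Y/U)}{B_iU^{1/n}}\sup_{|\theta_m|\le1}\
    \sumf_{|u|\le U}\Bigl|\sum_{|m|\le B_i/|dg|}
                            \beta_m\theta_m\cb_m(u)\Bigr|^2 .
\]
Theorem \ref{thm:DF} and the bound for $Y$ give
\[
 E_i\ll B^\eps\bigl(U^{-1/n}|g|^{-1}+r^{-1/n}\bigr)\|\lambda^{dg}\|^2 .
\]
Put $D=B^{1/(20n)}$. Call a piece \emph{central} if $B/B_1$, $B/B_2$,
$|d|$, $|g|$ and $U$ are all at most $D$. By \eqref{eq:divisor}, the other
pieces contribute $O(B^{-c}\MM\|\lambda\|^2)$ in total, for some $c>0$.

For the central pieces we use a weighted sieve that has no loss. Let
$\varpi(m)=\sum_{y\mid m}|y|^{-1/n}$. We claim that
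\begin{equation}\label{eq:weighted}
 \sumf_{|u|\le U}\Bigl|\sum_{|m|\le M}c_m\cb_m(u)\Bigr|^2
       \ll\bigl(M+U^2M^{1-1/(2n)}\bigr)\sum_m\frac{|c_m|^2}{\varpi(m)} .
\end{equation}
By duality it suffices to bound the absolute row sums of the matrix with
entries $\sum_m\varpi(m)w(|m|/M)\chi_m(u)\cb_m(u')$. Its diagonal entries
are $O(M)$. For $u\ne u'$ the associated Dirichlet series is
$L(s,\xi)L(s+1/n,\xi)$, with $\xi$ nonprincipal and of level of norm at
most $U^2$. Moving to $\Rea s=1-1/(2n)$ bounds the entry by
$O(UM^{1-1/(2n)})$. This proves \eqref{eq:weighted}.

On a central piece $M=B_i/|dg|\ge B^{1/2}$, so $U^2\le M^{1/(2n)}$. Hence
\[
 E_i\ll U^{-1/n}|g|^{-1}\sum_m|\lambda_{dgm}|^2/\varpi(m).
\]
The sums of \eqref{eq:piece} over $B_1$, $B_2$ and $U$ are now geometric.
Put $y=dg$, and note that $\varpi(ym)\le\tau(y)\varpi(m)$ and
$\tau(y)^3\ll|y|^{1/(2n)}$. For any $z\ge1$, the central pieces with
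$|dg|\ge z$ contribute
\begin{equation}\label{eq:central}
 \ll\MM\sum_b\frac{|\lambda_b|^2}{\varpi(b)}
       \sum_{y\mid b,\ |y|\ge z}\frac{\tau(y)^3}{|y|^{2/n}}
       \ll z^{-1/(2n)}\MM\|\lambda\|^2 .
\end{equation}
Taking $z=1$ proves $\Upsilon(A,B)\ll\MM$.

\subsection{The lower bound on all rows}

The unit column gives $\Upsilon(A,B)\gg A$, so we may assume that $X$
exceeds a large constant. Let $z$ be large and fixed, and let $\Pi$ be the
product of the primes of $I$ of norm at most $z$. Fix a smooth, nonzero
$V\ge0$ supported in $(1/2,1)$. Take
\[
 \lambda_b=\overline{\gamma(b)}\,V(|b|/B)
\]
for squarefree $b$ in the principal class with $(b,\Pi)=1$, and
$\lambda_b=0$ otherwise. Then $\|\lambda\|^2\ll B$, uniformly in $z$. By
\eqref{eq:central}, the central pieces with $dg\ne1$ contribute
$O(z^{-1/(2n)}\MM B)$.

Suppose that $d=g=1$. Then $\beta_m=V(|m|/B)$ on the support of $\lambda$.
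If $1<|u|\le D$, expand the class condition into characters. Each sum over
$m_i$ then involves a nonprincipal character of level $\rad(ut\Pi)$, with
$|t|\le B^{2/3}$. After the Mellin separation it is
$O_z((1+|s|)^{O(1)}B^{7/8})$, by \eqref{eq:sf-count}. These terms total
$O_z((A/B)X^{1/n}DB^{7/4})=O_z(\MM B^{4/5})$.

For $u=1$, restore the negligible terms and apply \eqref{eq:power-count}
to $w^\#$ at the scale $|m_1m_2|/A\asymp X$. The errors total
$O(ABX^{1/(2n)})$. The main term is a fixed nonzero constant times
\[
 A^{1-1/n}\sum_{m_1,m_2}\beta_{m_1}\beta_{m_2}|m_1m_2|^{1/n-1/2}
                          \prod_{p\mid m_1m_2}(1-|p|^{-1}).
\]
By \eqref{eq:sf-count} and Mertens' theorem, $\sum_m\beta_m\gg B/\log z$
for $B$ large in terms of $z$. The product is at least
$1-\sum_{p\mid m_1m_2}|p|^{-1}$, and
$\sum_m\beta_m\sum_{p\mid m}|p|^{-1}\ll B/z$. Thus the displayed sum is
$\gg\MM B/\log^2z$. Altogether, the left side of \eqref{eq:gram} is at
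least
\[
 \MM B\Bigl\{\frac{c_1}{\log^2z}-O\bigl(z^{-1/(2n)}+X^{-1/(2n)}\bigr)
                                         -O_z(B^{-c_2})\Bigr\}
\]
with $c_1,c_2>0$. Choose $z$ first, and then take $X$ and $B$ large. This
gives $\Upsilon(2A,B)\gg\MM$. Replacing $A,\delta$ by $A/2,\delta/2$ gives
$\Upsilon(A,B)\gg\MM$.

\subsection{Squarefree rows}

Let $\|\lambda\|=1$. Write each row as $ut^n$, and let $h$ be the powerful
part of $u$. Put $T=B^{\delta/(100n)}$. We first show that three sets of
rows contribute $o(\MM)$ to $\sum_{|a|\le A}|P_\lambda(a)|^2$.

\emph{Rows with $|t|>T$.} By Theorem \ref{thm:DF} these give
\[
 \ll B^\eps\sum_{T<|t|\le A^{1/n}}\Delta(A/|t|^n,B)
        \ll B^\eps\MM\,(T^{-1}+r^{-1+2/n}).
\]

\emph{Rows with $|t|\le T$ and $|h|>r^{3/2}$.} Corollary
\ref{cor:tails}(a) gives $O(TB^\eps\MM(X^{-1/n}+r^{-1/(2n)}))$. This
suffices if $A\le B^{19/10}$. For larger $A$, put
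$L=Ar^{-3/4}\in[B,B^{5/4}]$. There are $O(L)$ possible $u$, and each has
$|\rad u|\le L$. For fixed $t$ we have
$P_\lambda(ut^n)^2=\sum_{|m|\le B^2}c_m\chi_m(u)$ with $\|c\|\ll B^\eps$.
Duality and \eqref{eq:PV}, used as in the proof of \eqref{eq:weighted},
give
\[
 \sum_u|P_\lambda(ut^n)|^4\ll B^\eps(B^2+L^2).
\]
By Cauchy's inequality these rows contribute
$\ll TL^{3/2}B^\eps\le TB^{15/8+\eps}=o(A)$.

\emph{Rows with $|t|\le T$ and $r^{1/4}<|h|\le r^{3/2}$.} Since
$r^{-1}\le|h|^{-2/3}$,
\[
 \Delta(A/|h|,B)\ll\MM\bigl(|h|^{-1+1/n}+r^{-1}+r^{-1+3/n}|h|^{-2/n}\bigr)
                 \ll\MM|h|^{-2/3}.
\]
Theorem \ref{thm:DF}, summed over $h$ and $t$, gives
$O(TB^\eps r^{-1/24}\MM)$.

In the remaining rows $|ht^n|\le r^{1/2}$, so $A/|ht^n|\ge B^{1+\delta/2}$.
Fixing $h$ and $t$ twists $\lambda_b$ by $\chi_b(ht^n)$ and leaves a sum
over squarefree rows. This sum is at most $\Xi_n(A,B)$. By the upper bound
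already proved, it is also $O(\MM|ht^n|^{-1+1/n})$. The series
$\sum_{h,t}|ht^n|^{-1+1/n}$ converges, because $h$ is powerful and $n\ge3$.
Thus, for every $\eta>0$, there is $C_\eta$ such that
\[
 \Upsilon(A,B)\le C_\eta\,\Xi_n(A,B)+(\eta+o(1))\MM .
\]
A small fixed $\eta$ gives $\Xi_n(A,B)\gg\MM$. Since $\Xi_n\le\Upsilon$,
Proposition \ref{prop:unbalanced} follows. \qed

\section{A scaling law for chains of Gauss sums}
\label{sec:chains}

Put $\alpha=(1+1/n)/2$, and let $R\ge2$. A character has \emph{complexity}
$R$ if its level has norm at most $R$. A smooth function $W$ on
$(0,\infty)^\ell$ has complexity $R$ if it is supported in
$[R^{-1},R]^\ell$ and $\|W\|_{C^j}\ll_jR^{j+1}$ for every $j\ge0$.
Implied constants below may depend on the constants in these derivative
bounds, but exponents do not.

A \emph{pattern} of length $\ell\ge1$ is a vector
$\sigma=(\sigma_0,\dots,\sigma_\ell)$ of signs with $\sigma_0=1$ and
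$\sigma_\ell=-1$. Given a weight $W$ and characters $\xi_1,\dots,\xi_\ell$
of complexity $R$, define the \emph{chain}
\[
 \mathcal S(N)=N^{-1-(\ell-1)\alpha}\sums_{x_1,\dots,x_\ell}
   W\Bigl(\frac{|x_1|}N,\dots,\frac{|x_\ell|}N\Bigr)
   \prod_{j=1}^\ell\xi_j(x_j)\gamma(x_j)^{-(\sigma_{j-1}+\sigma_j)/2}
   \prod_{j=1}^{\ell-1}\chi_{x_j}(x_{j+1})^{\sigma_j}.
\]
The exponent $-1$ denotes complex conjugation. Let $\CC_\sigma$ be the
collection of these functions of $N$. We call such a collection
\emph{stable} if there are $C,c>0$ for which every member of complexity
$R$ satisfies
\[
 \mathcal S(N')-\mathcal S(N)\ll R^CN^{-c}\qquad(1\le N\le N'\le2N).
\]

\begin{proposition}\label{prop:chains}
For every pattern $\sigma$, the collection $\CC_\sigma$ is stable.
\end{proposition}

The variable $x_i$ carries no Gauss sum when $\sigma_{i-1}\ne\sigma_i$.
Poisson summation in that variable will interchange the two signs, and we
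shall argue by induction on the pattern. If $1<i<\ell$ is such an index,
let $\CC^{\rm all}_{\sigma,i}$ be the collection obtained by letting $x_i$
run over all of $I$. Let $\CC^{\rm cop}_{\sigma,i}$ be obtained from it by
imposing $(x_{i-1},x_{i+1})=1$.

\subsection{Reductions and a priori bounds}

Write $F\lesssim G$ for $F\ll_\eps R^{O(1)}N^\eps G$. A collection
\emph{reduces} to certain others if there are $C,c>0$ with the following
property. For every member $\mathcal S$ of complexity $R$ and every
$D\ge2$, there are members $\mathcal S_\nu$ of the other collections, of
complexity $(RD)^C$, and constants $c_\nu$ with $\sum|c_\nu|\ll(RD)^C$,
such that
\[
 \mathcal S(N)-\sum_\nu c_\nu\mathcal S_\nu(N)\lesssim D^{-c}
                          \qquad\text{for all }N\ge(RD)^C .
\]
We allow several such steps in succession. An error
$\lesssim D^{O(1)}N^{-c}$ is also acceptable, since $C$ may be increased.

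A collection that reduces to stable ones is stable. Indeed, the difference
$\mathcal S(N')-\mathcal S(N)$ is then $\lesssim D^{-c}+D^{O(1)}N^{-c'}$,
and we take $D$ to be a small power of $N$. If $N<(RD)^C$ for this choice,
then $R$ exceeds a fixed power of $N$ and the trivial bound suffices.

Two operations will be used freely. First, a bounded function of the images
of the $x_j$ in groups $\RR_q$, with $|q|\le(RD)^{O(1)}$, can be expanded
into characters. In particular, (F2) lets us reverse any residue symbol.
Second, we may \emph{extract} a fixed divisor $y$ of $x_j$, with
$|y|\le(RD)^{O(1)}$, by writing $x_j=yx_j'$. By (F1) and
\eqref{eq:twisted}, this rescales the weight and multiplies
$\xi_{j-1},\xi_j,\xi_{j+1}$ by characters of level dividing $\rad y$.
The pattern is unchanged.

Suppose that $W$ is a product of bounded one-variable weights. By Theorem
\ref{thm:DF}, each residue symbol between squarefree variables is a matrix
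of norm $\lesssim N^\alpha$. Hence $\mathcal S(N)\lesssim1$ on $\CC_\sigma$.
At an index $1<i<\ell$ with $\sigma_{i-1}\ne\sigma_i$, summing inward from
both ends expresses a chain through sums
\begin{equation}\label{eq:node}
 N^{-1-2\alpha}\sum_a\xi(a)W_i(|a|/N)\sums_{b_1,b_2}
       f_1(b_1)\overline{f_2(b_2)}\,\chi_{b_1}(a)\cb_{b_2}(a).
\end{equation}
Here $a=x_i$, and $b_1,b_2$ are its two neighbors. The $f_j$ are supported
on $N/R\le|b|\le RN$ and satisfy $\|f_j\|\lesssim N^{1/2}$, so
$\sum_b|f_j(b)|\lesssim N$. If $\xi(a)W_i(|a|/N)$ is replaced by any
bounded coefficients supported on $|a|\le YN$, then \eqref{eq:all-rows}
bounds \eqref{eq:node} by
\begin{equation}\label{eq:apriori}
 \lesssim Y^{1/n}+Y^{1+\eps}.
\end{equation}
By M\"obius inversion and \eqref{eq:divisor}, this remains true under the
condition $(b_1,b_2)=1$. Thus $\mathcal S(N)\lesssim1$ for product weights
in all three collections.

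A general weight can be expanded in a Fourier series of period $4R$ in each
variable, multiplied by a product of smooth cutoffs. The coefficients of
the frequencies exceeding $D$ have absolute sum $\ll R^{O(1)}D^{-1}$.
Each collection therefore reduces to its members with product weights, and
we assume a product weight at the start of each step below.

To detect squarefree ideals, put
\[
 \mu_D(a)=\sum_{l^2\mid a,\ |l|\le D}\mu(l).
\]
The difference $\mu^2(a)-\mu_D(a)$ is bounded by $\tau(a)$. It vanishes
unless $l^2\mid a$ for some $l$ with $|l|>D$.

\subsection{A sign change at an end}

\begin{lemma}\label{lem:end}
If $\sigma_1=-1$ or $\sigma_{\ell-1}=1$, then $\CC_\sigma$ is stable.
\end{lemma}

\begin{proof}
For $\ell=1$ use \eqref{eq:sf-count}. For $\ell\ge2$, one end variable $a$
carries no Gauss sum. Up to conjugation, we must consider
\[
 N^{-1-\alpha}\sum_a\mu^2(a)\xi(a)W(|a|/N)P_f(a),
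\]
with $f$ as in \eqref{eq:node}. Replacing $\mu^2$ by $\mu_D$ affects
$O(RN/D)$ values of $a$. By Cauchy's inequality and \eqref{eq:all-rows},
the error is $\lesssim D^{-1/2}$. Every $b$ in the support of $f$ is
squarefree with $|b|\ge N/R>R$, so $\xi\chi_b$ is nonprincipal. For each
$l$ and $b$, the sum over multiples $a$ of $l^2$ is $\lesssim N^{1/2}$, by
\eqref{eq:PV}. The total is $\lesssim DN^{1/2-\alpha}=DN^{-1/(2n)}$.
Thus the collection reduces to zero.
\end{proof}

\subsection{Interchanging two signs}

\begin{lemma}\label{lem:swap}
Let $1<i<\ell$ and $(\sigma_{i-1},\sigma_i)=(1,-1)$. Let $\sigma'$ be the
pattern with these two signs interchanged.
\begin{enumerate}
\item[(a)] $\CC_\sigma$ reduces to $\CC^{\rm all}_{\sigma,i}$.
\item[(b)] $\CC^{\rm all}_{\sigma,i}$ reduces to
$\CC^{\rm cop}_{\sigma,i}$, and $\CC^{\rm cop}_{\sigma',i}$ reduces to
$\CC^{\rm all}_{\sigma',i}$.
\item[(c)] $\CC^{\rm cop}_{\sigma,i}$ reduces to
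$\CC^{\rm cop}_{\sigma',i}$.
\item[(d)] $\CC^{\rm all}_{\sigma',i}$ reduces to $\CC_{\sigma'}$ together
with the products of two chains with patterns
$(\sigma'_0,\dots,\sigma'_{i-1})$ and $(\sigma'_i,\dots,\sigma'_\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the form \eqref{eq:node}, and let $q$ be the level of $\xi$.

(a) We first arrange that $n$th powers make no main contribution. Replace
$W_i(x)$ by $W_i(x)-D^{1/n}W_i(Dx)$, whose Mellin transform vanishes at
$1/n$. Since $a$ is squarefree, Theorem \ref{thm:DF} bounds the change by
\[
 \lesssim D^{1/n}N^{-2\alpha}\Delta(N/D,N)\ll(D/N)^{1/n}+D^{-1/n}.
\]
This is a reduction. We may therefore start afresh, with new $R$ and $D$,
under the assumption $\widetilde W_i(1/n)=0$.

Now replace $\mu^2(a)$ by $\mu_D(a)$. Extracting $l^2$ from $a$ gives
members of $\CC^{\rm all}_{\sigma,i}$. It remains to bound the
contribution of $\mu^2-\mu_D$. The terms $a=ut^n$ with $|u|>D$ lie in
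$\mathcal E_D$. They are acceptable by Cauchy's inequality and Corollary
\ref{cor:tails}(b).

If $|u|\le D$, then $t\ne1$ because $|a|\ge N/R$, and so $\mu^2(a)=0$.
Fix $u$ and a squarefree $l$ with $|l|\le D$. The condition $l^2\mid ut^n$
is equivalent to $l'\mid t$, where $l'$ is the product of the primes
$p\mid l$ with $p^2\nmid u$. The characters depend on $t$ only through the
condition $(t,qb_1b_2)=1$. Hence \eqref{eq:power-count} applies to the sum
over $t/l'$. Its main term vanishes, and its error is
$\lesssim N^{1/(2n)}$. Summing trivially over $u,l,b_1,b_2$ gives
$\lesssim D^2N^{-1/(2n)}$.

(b) Let $\theta$ be supported on $|g|>D$, with $|\theta(g)|\le\tau(g)$.
Insert $\sum_{g\mid(b_1,b_2)}\theta(g)$ into \eqref{eq:node}. For each $g$,
apply \eqref{eq:all-rows} with column cutoff $RN/D$, and then sum over $g$
by \eqref{eq:divisor}. The result is $\lesssim N^{-1/n}+D^{-2/n}$.

The indicator of $|(b_1,b_2)|>D$ has this form. Extracting each smaller
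greatest common divisor from $b_1$ and $b_2$ gives the first reduction.
For the second, write $1_{(b_1,b_2)=1}=\sum_{g\mid(b_1,b_2)}\mu(g)$,
discard $|g|>D$ by the same estimate, and extract $g$.

(c) Here $b_1=x_{i-1}$ and $b_2=x_{i+1}$. Extract $(b_j,q)$ from $b_j$;
this does not change the level $q$. Then fix the images of $b_1,b_2$ in
$\RR_q$. The character $\psi=\xi\chi_{b_1}\cb_{b_2}$ is nonprincipal, since
$b_1b_2\ne1$. Mellin inversion and Lemma \ref{lem:poisson}(a) give
\[
 \sum_a\psi(a)W_i\Bigl(\frac{|a|}N\Bigr)
  =\gamma(b_1)\overline{\gamma(b_2)}\sum_k\overline\psi(k)\,
     W^\dagger\Bigl(\frac{|b_1|}N,\frac{|k|}N,\frac{|b_2|}N\Bigr),
\]
where
\[
 W^\dagger(y_1,y,y_2)=\frac1{2\pi\mathrm i}\int_{(-1)}
         \widetilde W_i(s)G(s)(y_1y_2)^{1/2-s}y^{s-1}\,ds .
\]
The powers of $N$ cancel, so $W^\dagger$ does not depend on $N$. The two
residue symbols at the $i$th variable have been conjugated. The exponent of
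$\gamma(x_{i-1})$ has risen by one, and that of $\gamma(x_{i+1})$ has
fallen by one. These are exactly the changes from $\sigma$ to $\sigma'$.

To truncate $k$, consider a dyadic range $|k|\asymp YN$. Use the line
$\Rea s=1-1/(2n)$ if $Y\le1$, and $\Rea s=-1$ otherwise. By
\eqref{eq:apriori}, the range contributes
$\lesssim\min(Y^{1/(2n)},Y^{-1/2})$. We may therefore insert a smooth
cutoff in $y$ that equals one on $[D^{-1},D]$. The resulting weight has
complexity $(RD)^{O(1)}$.

(d) Write $a=ut^n$, and let $h$ be the powerful part of $a$. The terms with
$a\in\mathcal E_D$ are acceptable by Corollary \ref{cor:tails}(b). Every
other term has $|h|\le D$ or $|u|\le D$. These cases are disjoint, since
together they would give $|a|\le D^2<N/R$. In the first case, extracting
$h$ gives members of $\CC_{\sigma'}$.

In the second case, fix $u$. The characters at $t^n$ give
\[
 1_{(t,qb_1b_2)=1}=1_{(t,q)=1}\sum_{e_1\mid(t,b_1)}\ \sum_{e_2\mid(t,b_2)}
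                                            \mu(e_1)\mu(e_2).
\]
By Cauchy's inequality, $\sum_{e\mid b}|f_j(b)|\lesssim N|e|^{-1/2}$.
A pair $(e_1,e_2)$ therefore contributes
$\lesssim|\operatorname{lcm}(e_1,e_2)|^{-1}|e_1e_2|^{-1/2}$. The sum of
this bound over $e_2$ is $\ll\tau(e_1)|e_1|^{-3/2}$. Hence the pairs with
$\max(|e_1|,|e_2|)>D^4$ contribute $\lesssim D^{-1}$, even after summation
over $u$.

For the other pairs, evaluate the sum over $t$ by \eqref{eq:power-count}.
It equals $N^{1/n}$ times a constant independent of $N,b_1,b_2$, up to
errors whose total is $\lesssim D^{O(1)}N^{-1/(2n)}$. In the main term the
variables on the two sides of $a$ are separated. Extract $e_j$ from $b_j$.
This leaves a product of two chains with the stated patterns, each of which
begins with $1$ and ends with $-1$. The normalizations agree, because
\[
 \bigl(1+(i-2)\alpha\bigr)+\bigl(1+(\ell-i-1)\alpha\bigr)+\frac1n
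                                        =1+(\ell-1)\alpha .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chains}]
We induct on $\ell$ and, for fixed $\ell$, on the number of pairs $j<j'$
with $(\sigma_j,\sigma_{j'})=(1,-1)$. By Lemma \ref{lem:end} we may assume
that $\sigma_1=1$ and $\sigma_{\ell-1}=-1$. Then Lemma \ref{lem:swap}
applies at some index $i$. The pattern $\sigma'$ has one such pair fewer,
so $\CC_{\sigma'}$ is stable. The shorter chains are stable and
$\lesssim1$, so their products are stable. Hence $\CC_\sigma$ is stable.
\end{proof}

\section{An inverse theorem}
\label{sec:inverse}

Given characters $\xi_1,\dots,\xi_j$ and one-variable weights
$W_1,\dots,W_j$ of complexity $R$, define functions of a squarefree ideal
$x$ by
\begin{align*}
 v^{(1)}_N(x)&=N^{-1/2}\gamma(x)\xi_1(x)W_1(|x|/N),\\
 v^{(i)}_N(x)&=N^{-\alpha}\gamma(x)\xi_i(x)W_i(|x|/N)
                 \sums_{x'}v^{(i-1)}_N(x')\,\cb_x(x').
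\end{align*}
We call $v_N=v_N^{(j)}$ a \emph{test sequence} of depth $j$ and complexity
$R$. The same data define $v_{N'}$ at any other scale $N'$.

\begin{proposition}\label{prop:inverse}
For every integer $j\ge0$ and every $C\ge1$ there are $C',\delta_0>0$ with
the following property. Let $0<\delta\le\delta_0$, let $N$ be large in
terms of $j,C,\delta$, and put $R=N^\delta$. Suppose that $B\ge NR^{-C}$
and $RB\le A\le NR^C$. Let $\lambda$ be supported on $n$-free ideals of
norm at most $B$, with $\|\lambda\|\le1$ and
\[
 \sum_{|a|\le A}|P_\lambda(a)|^2\ge R^{(1-j)/(2n)}\MM(A,B).
\]
Then there are an $n$-free $y$ with $|y|\le R^{C'}$ and a test sequence of
depth at most $j$ and complexity $R^{C'}$ such that
\[
 \Bigl|\sum_m\lambda^y_mv_N(m)\Bigr|\ge R^{-C'} .
\]
\end{proposition}

It will be essential that $C'$ does not depend on $\delta$.

\begin{proof}
Exponents $O(1)$ in this proof depend only on $j$ and $C$. We choose $\eps$
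after $\delta$, so that every loss $N^\eps$ is a tiny power of $R$.
Put $\theta=R^{(1-j)/(2n)}$. When $A$ and $B$ are both $NR^{O(1)}$ and
$\delta_0$ is small, we have $A+B\le N^{-1/(2n)}\theta\MM$. For $j=0$ the
hypothesis thus contradicts \eqref{eq:all-rows}, and there is nothing to
prove. Let $j\ge1$, and assume the result for $j-1$ and all $C$.

\emph{Localization.} Split $\lambda$ by classes and by a smooth dyadic
partition of unity. Some part, supported on $B_1/4\le|b|\le B_1$ with
$B_1\le2B$, has energy at least $N^{-\eps}\theta\MM(A,B)$.
By \eqref{eq:all-rows}, $B_1\ge BR^{-O(1)}$. The cutoff and the class
condition can be absorbed into the last weight and character of a test
sequence. We may therefore rename this part $\lambda$, and rename $B_1$ as
$B$. Now $A\ge RB/2$.

\emph{Reflection.} Lemma \ref{lem:reflection} gives
\[
 \sum_yT_y\ge N^{-\eps}\theta,\qquad
 T_y\le N^\eps\bigl(N^{-1/(2n)}\theta+|y|^{-1/n}\bigr)\|\lambda^y\|^2 .
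\]
By \eqref{eq:divisor} we may discard $|y|>(R/\theta)^n$. Of the $R^{O(1)}$
remaining $y$, we may discard those with $\|\lambda^y\|\le R^{-C_1}$, for a
large $C_1=O(1)$. By \eqref{eq:divisor} again, some $y$ that is left has
$T_y\ge N^{-\eps}\theta\|\lambda^y\|^2$. Choose $z,U,\xi,s$ that attain
$T_y$ within a factor two, and put
\[
 \beta_m=\lambda^y_m\gamma(m)\xi(m)(|ym|/B)^s,\qquad
 F(u)=\sum_m\beta_m\cb_m(u).
\]
Then $\|\beta\|\asymp\|\lambda^y\|\ge R^{-O(1)}$. Let
$\phi(u)=w(|u|/U)F(u)$ on the $n$-free $u$ of one class, chosen to maximize
$\|\phi\|$, and let $\phi=0$ elsewhere. With the factor $Z^\eps$ from the
range of $U$, set
\[
 A'=4Z^\eps B/z,\qquad B'=2U .
\]
Then $A'=NR^{O(1)}$ and $A'\ge RB'$. Also $\beta$ is supported on
$|m|\le A'$, because $z\le|y|$. The lower bound for $T_y$ becomes
\begin{equation}\label{eq:gain}
 \frac{\|\phi\|^2}{\|\beta\|^2}\ge N^{-\eps}\theta Bz^{-1+1/n}U^{1/n}
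        \ge N^{-\eps}\theta\,(B/U)^{1/n}\MM(A',B').
\end{equation}
On the other hand, $0\le w\le1$, Cauchy's inequality and (F2) give
\[
 \|\phi\|^2\le\sum_u\overline{\phi(u)}F(u)
       \le\|\beta\|\Bigl(\sum_{|m|\le A'}|P_\phi(m)|^2\Bigr)^{1/2}.
\]
So the unit vector $\phi/\|\phi\|$ has energy at least
$\|\phi\|^2/\|\beta\|^2$ on the rows $|m|\le A'$. By \eqref{eq:all-rows},
this energy is at most $N^\eps(A'+\MM(A',B'))$. Comparison with
\eqref{eq:gain} shows that either $U\le R^{O(1)}$ or $U\ge NR^{-O(1)}$.

\emph{Small $U$.} By \eqref{eq:gain}, $\|\phi\|^2\ge NR^{-O(1)}$. Hence
$|F(u)|\ge N^{1/2}R^{-O(1)}$ for some $u$ with $|u|\le R^{O(1)}$. The
character $m\mapsto\xi(m)\cb_m(u)$ has complexity $R^{O(1)}$. Since
$|s|\le R$, the factor $(|ym|/B)^s$ agrees on the support of $\lambda^y$
with a weight of complexity $R^{O(1)}$ in $|m|/N$. This is the required
correlation, with depth one.

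\emph{Large $U$.} Since $B/U\ge N^{-\eps}R$, the right side of
\eqref{eq:gain} is at least $R^{1/(2n)}\theta\MM(A',B')$. The induction
hypothesis therefore applies to $\phi/\|\phi\|$. It gives $y'$ with
$|y'|\le R^{O(1)}$, and a test sequence $v'_N$ of depth at most $j-1$ and
complexity $R^{O(1)}$, such that
\[
 \Bigl|\sums_{(x,y')=1}\phi(y'x)v'_N(x)\Bigr|
            \ge R^{-O(1)}\|\phi\|\ge R^{-O(1)}N^\alpha .
\]
The last step uses \eqref{eq:gain}. Absorb $w(|y'x|/U)$, the coprimality
condition and the class condition into $v'_N$, and call the result $v''_N$.
The definition of $F$ now gives
\[
 \Bigl|\sum_m\beta_m\cb_m(y')\,N^{-\alpha}\sums_xv''_N(x)\,\cb_m(x)\Bigr|
                                             \ge R^{-O(1)} .
\]
This is a correlation of $\lambda^y$ with a test sequence of depth at most
$j$.
\end{proof}

\section{Dilation and the full parameter range}
\label{sec:dilation}

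\subsection{Moving an extremal vector between scales}

Put $\Phi(r,N)=N^{-1-1/n}\,\Xi_n(rN,N)$.

\begin{proposition}\label{prop:dilation}
There is $0<\delta<1$ such that, for large $N$, $1\le r\le N^\delta$ and
$N/2\le N_1\le2N$,
\[
 1+\Phi(r,N)^{1/2}\le\bigl(1+O(N^{-\delta})\bigr)
                                \bigl(1+\Phi(r,N_1)^{1/2}\bigr).
\]
\end{proposition}

\begin{proof}
Take $C'$ and $\delta_0$ from Proposition \ref{prop:inverse} with $j=8n+1$
and $C=2$. Let $R=N^\delta$, where $\delta\le\delta_0$ will be chosen
below. Choose smooth functions $V,V_1$ with values in $[0,1]$ as follows.
The column cutoff $V$ equals one on $[0,1]$, vanishes beyond $1+1/R$, and
satisfies $V^{(k)}\ll_kR^k$. The row cutoff $V_1$ equals one on
$[R^{-2n},r]$, vanishes beyond $r(1+1/R)$, and has complexity $R^{O(1)}$.
Define a seminorm by
\[
 \langle\!\langle\lambda\rangle\!\rangle_N^2
       =N^{-2\alpha}\sums_aV_1(|a|/N)|P_\lambda(a)|^2 .
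\]
Let $\lambda$ be a unit vector attaining $\Xi_n(rN,N)$. By Theorem
\ref{thm:DF}, the rows with $|a|\le NR^{-2n}$ have energy
$O(N^{2\alpha}R^{-2})$ if $\delta$ is small. Hence
\begin{equation}\label{eq:start}
 \Phi(r,N)^{1/2}\le\langle\!\langle\lambda\rangle\!\rangle_N+O(1/R).
\end{equation}

Work in the finite-dimensional Hilbert space of sequences on squarefree $b$
with $|b|\le2N$. Consider the vectors
\[
 \omega_N(b)=V(|b|/N)\,1_{y\mid b}\,\overline{v_N(b/y)},
\]
where $|y|\le R^{C'}$ and $v_N$ is a test sequence of depth at most $j$ and
complexity $R^{C'}$. Let $\mathcal K$ be the closure of the set of finite
sums $\sum c_\omega\omega_N$ with $\sum|c_\omega|\le R^{C'}$. This set is
convex. Let $\lambda'$ be its nearest point to $\lambda$, and put
$\lambda''=\lambda-\lambda'$. Then
\[
 \Rea\langle\lambda'',x\rangle\le\Rea\langle\lambda'',\lambda'\rangle
                                   \qquad(x\in\mathcal K).
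\]
Take $x=0$ and expand $\|\lambda'+\lambda''\|^2=1$. This gives
$\|\lambda'\|\le1$, $\|\lambda''\|\le1$ and
$\Rea\langle\lambda'',\lambda'\rangle\le1/2$. Taking for $x$ a multiple of
$\omega_N$ then gives $|\langle\lambda'',\omega_N\rangle|\le R^{-C'}/2$ for
every $\omega_N$.

Thus the vector $V(|b|/N)\lambda''_b$ fails the conclusion of Proposition
\ref{prop:inverse}, applied with $A=4RN$ and $B=2N$. Its energy is
therefore less than $R^{-4}\MM(4RN,2N)\ll R^{-3}N^{2\alpha}$, and its
seminorm is $O(1/R)$. Approximate $\lambda'$ closely by a finite sum
$\sum c_\omega\omega_N$. Keeping the same coefficients, define at any scale
$N'$ the vector
\[
 \Lambda_{N'}(b)=V(|b|/N')\sum c_\omega\,\omega_{N'}(b)
\]
on squarefree $b$. Since $V(|b|/N)\lambda_b=\lambda_b$, \eqref{eq:start}
yields
\begin{equation}\label{eq:structured}
 \|\Lambda_N\|\le1+1/R,\qquad
 \Phi(r,N)^{1/2}\le\langle\!\langle\Lambda_N\rangle\!\rangle_N+O(1/R).
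\end{equation}

Expand $\|\Lambda_{N'}\|^2$ and
$\langle\!\langle\Lambda_{N'}\rangle\!\rangle_{N'}^2$. Consider a pair of
vectors $\omega$, with divisors $y_1,y_2$ and depths $j_1,j_2$. In the
first expansion, extract $\operatorname{lcm}(y_1,y_2)$ from $b$. The two
Gauss sums at the remaining variable cancel. We obtain chains of length
$j_1+j_2-1$, whose pattern consists of $j_1$ signs $1$ followed by $j_2$
signs $-1$. In the second expansion the row $a$ joins the two test
sequences. We obtain chains of length $j_1+j_2+1$, with $j_1+1$ signs $1$
followed by $j_2+1$ signs $-1$. In both cases the power of $N'$ is exactly
the normalization of the chain. The data are independent of $N'$ and have
complexity $R^{O(1)}$.

By Proposition \ref{prop:chains}, both quantities change by
$O(R^{C_2}N^{-c})$ as $N'$ ranges over $[N/4,2N]$. Only finitely many
patterns occur, and $C_2$ and $c$ are independent of $\delta$. Choose
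$\delta$ so that $R^{C_2}N^{-c}\le R^{-2}$.

Finally take $N'=N_1/(1+1/R)$. The vector $\Lambda_{N'}$ is supported on
$|b|\le N_1$, and its seminorm involves only rows with $|a|\le rN_1$. Hence
\[
 \langle\!\langle\Lambda_N\rangle\!\rangle_N
 \le\langle\!\langle\Lambda_{N'}\rangle\!\rangle_{N'}+O(1/R)
 \le(1+1/R)^\alpha\,\Phi(r,N_1)^{1/2}\|\Lambda_{N'}\|+O(1/R).
\]
Since $\|\Lambda_{N'}\|\le1+O(1/R)$, the result follows from
\eqref{eq:structured}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:asymptotic}]
Let $N$ be large and $1\le r\le N^\delta$. Apply Proposition
\ref{prop:dilation} in both directions. It shows that
$\log(1+\Phi(r,\cdot)^{1/2})$ varies by $O(N^{-\delta})$ on $[N,2N]$.
Summing over dyadic intervals, we find that
$\Phi(r)=\lim_{N\to\infty}\Phi(r,N)$ exists and that
\begin{equation}\label{eq:limit}
 \Phi(r,N)=\Phi(r)+O\bigl((1+\Phi(r))N^{-\delta}\bigr)
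                              \qquad(1\le r\le N^\delta).
\end{equation}

For large $r$, take $N=r^{1/\delta}$. Then $rN=N^{1+\delta}$, so
Proposition \ref{prop:unbalanced} gives $\Phi(r,N)\asymp r^{1-1/n}$.
By \eqref{eq:limit}, $\Phi(r)\asymp r^{1-1/n}$ for all $r$ at least some
constant $r_0$. For $1\le r\le r_0$, monotonicity of $\Xi_n$ in both
cutoffs gives
\[
 r_0^{-1-1/n}\Phi(r_0)\le\Phi(1)\le\Phi(r)\le\Phi(r_0).
\]
Therefore
\begin{equation}\label{eq:size}
 \Phi(r)\asymp r^{1-1/n}\qquad(r\ge1).
\end{equation}
Together with \eqref{eq:limit}, this proves the theorem for $r\ge1$.
For $r<1$, apply that case to the transposed family, with scale $rQ$ and
ratio $1/r$, and halve $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Transposing if necessary, assume that $A\ge B$. Then
$\Delta(A,B)\asymp A+\MM$. If $A\ge B^2$, the unit column and Proposition
\ref{prop:unbalanced} give
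\[
 A\ll\Xi_n(A,B)\le\Xi_n(A,A^{1/2})\ll A .
\]
If $A<B^2$, then $\Delta(A,B)\asymp\MM$, and we may assume that $B$ is
large. Let $\delta$ be as in Theorem \ref{thm:asymptotic}. For
$A\ge B^{1+\delta}$, apply Proposition \ref{prop:unbalanced}. For
$A\le B^{1+\delta}$, Theorem \ref{thm:asymptotic} and \eqref{eq:size} give
\[
 \Xi_n(A,B)\asymp(A/B)^{1-1/n}B^{1+1/n}=\MM .\qedhere
\]
\end{proof}

\end{document}
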